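# An elementary and unconditional proof of Price's law on five-dimensional Myers–Perry black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peters recently proved a sharp Price law for scalar waves on subextremal (1+4)-dimensional Myers–Perry spacetimes, assuming mode stability on the real axis. We give a short proof that uses only ODE estimates and energy identities, and we remove the assumption. The main observation is that the exact radial potential is convex in a suitable coordinate.

## 1. Introduction

### 1.1 The theorem

Fix $a,b\in\mathbb R$ and $\mu=2\mathfrak m$ with $(|a|+|b|)^2<\mu$. Let $(\theta,\varphi_1,\varphi_2)$ be Hopf coordinates on $S^3$, let $\bar t$ be Boyer–Lindquist time, and put $T=\partial_{\bar t}$. Set
$$\Sigma=r^2+a^2\cos^2\theta+b^2\sin^2\theta,\qquad r^2\Delta_r=(r^2+a^2)(r^2+b^2)-\mu r^2=(r^2-r_+^2)(r^2-r_-^2),$$
where $|r_-|<r_+$ and $r_+r_-=ab$. The Myers–Perry metric has volume form $r\Sigma\,d\bar t\,dr\,d\omega$ and inverse (see [FS, Wu])
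$$\Sigma g^{-1}=\Delta_r\partial_r^2-\frac{\mathsf A^2}{r^4\Delta_r}+\frac{\mathsf B^2}{r^2}+\partial_\theta^2+\Big(\frac{\partial_{\varphi_1}}{\sin\theta}+a\sin\theta\,T\Big)^2+\Big(\frac{\partial_{\varphi_2}}{\cos\theta}+b\cos\theta\,T\Big)^2,\tag{1}$$
$$\mathsf A=(r^2+a^2)(r^2+b^2)T+a(r^2+b^2)\partial_{\varphi_1}+b(r^2+a^2)\partial_{\varphi_2},\qquad \mathsf B=abT+b\partial_{\varphi_1}+a\partial_{\varphi_2}.$$

We pass to regular coordinates by adding functions of $r$ to $\bar t,\varphi_1,\varphi_2$, and call the new time $t$. This replaces $\partial_r$ in (1) by $\partial_r+\mathsf K$, where $\mathsf K$ is an $r$-dependent combination of $T,\partial_{\varphi_1},\partial_{\varphi_2}$. We require that:

- $\mathsf K-\mathsf A/(r^2\Delta_r)$ is smooth across $r_+$;
- for large $r$, $\mathsf K=(-1+h(r))T$ with $h$ a symbol of order $-2$;
- $\Sigma g^{-1}(dt,dt)$ is bounded above by a negative constant.

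The time function $t_*$ of [P] has these properties. We work on $r\ge r_X$, where $|r_-|<r_X<r_+$. Write
$$P=\Sigma\,\nabla^\mu\nabla_\mu=P_0+P_1T+P_2T^2,$$
with $P_j$ acting in the space variables.

For a weight $w(t,r)$, we write $u\in\mathcal O(w)$ if $u$ and all its derivatives along $tT$, $r\partial_r$ and the rotations of $S^3$ are $O(w)$ on $t\ge t_0$. Here $t_0>0$ is arbitrary and fixed.

**Theorem 1.** *Let $\phi$ solve $\Box_g\phi=0$ with smooth compactly supported data $(\phi,T\phi)|_{t=0}=(\phi_0,\phi_1)$. Put*
$$E=t^{-3}\Big(\frac t{t+2r}\Big)^{3/2},\qquad c=\frac1{4\pi^2}\int_{r>r_+}(P_1\phi_0+P_2\phi_1)\,r\,dr\,d\omega .$$
*Then the radiation field $\lim_{r\to\infty}r^{3/2}\phi$ exists, and for every $\epsilon>0$,*
$$\phi-cE\in\mathcal O(t^{-1+\epsilon}E),\qquad \lim_{r\to\infty}r^{3/2}\phi-\frac{c}{2\sqrt2}\,t^{-3/2}\in\mathcal O(t^{-5/2+\epsilon}).$$

### 1.2 Previous results and what is new

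For small $a,b$, local energy decay was proved in [LMTT], and $t^{-2+\epsilon}$ pointwise decay in [M]. Hintz [H2] obtained sharp tails on general stationary backgrounds under spectral hypotheses. Cvetič, Pope, Whiting and Zhang [CPWZ] excluded exponentially growing modes on Myers–Perry; see [SW] for another proof.

Theorem 1 is Theorem 1.1 of Peters [P], who proves it **assuming real mode stability**. His is the only proof I know. It follows [H1] and uses:

- normal hyperbolicity of the trapped set, and the associated semiclassical estimates;
- the b-, scattering and second microlocal calculi;
- Vasy's limiting absorption and low-energy theorems, and the result of [CPWZ];
- a resolvent expansion on a blown-up space, evaluated with Hankel functions.

**What is new** is a proof that needs none of these, and that makes the theorem unconditional. It has four steps.

1. A Laplace transform gives mode stability, including on the real axis (§3).
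2. Convexity of the potential gives a polynomial bound for the radial Green function at all real frequencies, uniformly down to zero (§4).
3. This gives one weighted estimate for forward solutions (§5).
4. That estimate, applied to a third time integral of $\phi$ minus an explicit function, gives the tail (§6).

The proof is short because smooth data allow any polynomial loss in the frequencies. Only textbook results are quoted. The trapping theorem of [P] is not needed, but the appendix derives it from convexity too.

Several ideas are borrowed. The form (3) of the radial equation is due to Cvetič and Larsen [CL]. Section 3 uses Whiting's method [W, CPWZ] and the real-frequency flux argument of [SR], in the Fourier-transform form emphasized by Petersen and Vasy [PV]. That superradiant frequencies are not trapped is an insight of [DRSR]. The red-shift and $r^p$ multipliers come from [DR1, DR2]. Time integrals and profile subtraction come from [AAG, G], and the combination of scaling with elliptic estimates from [MTT].

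### 1.3 Conventions

The functions $t$ and $t+\varepsilon/r$ (for small $\varepsilon$) are time functions, and so is $\bar t$ on $r>r_+$. The boundary $r=r_X$ is a future spacelike boundary. Standard hyperbolic theory therefore gives the following.

- Compactly supported data stay compactly supported for a short time.
- If $f$ is smooth and vanishes for $t\le0$, then $P\phi=f$ has a unique *forward solution*, vanishing for $t\le0$. Its restriction to a compact set depends only on the values of $f$ on a compact set.
- Uniqueness also holds in $r>r_+$, where the level sets of $\bar t$ are Cauchy surfaces.

Since $\bar t-t\to+\infty$ as $r\to r_+$ and as $r\to\infty$, we may normalize $\bar t\ge t$.

Let $\mathcal D$ denote any polynomial in $T$, $r\partial_r$ and rotations, with $t$-independent coefficients in $\mathcal O(1)$. From (1),
$$P=P_\flat+r^{-2}\mathcal D+\mathcal DT,\qquad P_\flat=L_\flat-2r(r\partial_r+\tfrac32)T,\qquad L_\flat=(r\partial_r)^2+2r\partial_r+\Delta_{S^3}.\tag{2}$$
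Here $P_\flat$ is $r^2$ times the Minkowski wave operator in retarded time.

## 2. The radial equation

Rescale so that $r_+^2-r_-^2=4$, and put $z=(r^2-r_+^2)/4$. Consider functions with Boyer–Lindquist dependence $e^{-i\sigma\bar t+im_1\varphi_1+im_2\varphi_2}$. On them $\mathsf A=-iA$ and $\mathsf B=-iB$, where
$$B=ab\sigma-bm_1-am_2,\qquad A=\sigma r^4+\big((a^2+b^2)\sigma-am_1-bm_2\big)r^2+abB.$$
Then $P/4=\partial_z\,z(1+z)\,\partial_z+W$, with
$$W=\frac14\Big(\frac{A^2}{r^4\Delta_r}-\frac{B^2}{r^2}-\mathscr C\Big)=\sigma^2z+\frac{\alpha^2}z-\frac{\beta^2}{1+z}-\Lambda.\tag{3}$$
Here $-\mathscr C$ is the angular operator arising from the last three terms of (1), and
$$4\Lambda=-\Delta_{S^3}-\sigma^2q,\qquad q=r_+^2+\mu+a^2\cos^2\theta+b^2\sin^2\theta,$$
$$8\alpha=A(r_+)/r_+=r_+(\mu\sigma-am_1-bm_2)-r_-(bm_1+am_2).$$
One obtains $8\beta$ by exchanging $r_+$ and $r_-$ in the last expression. The second equality in (3) is the partial fraction expansion in $r^2$; the pole at $r^2=0$ cancels. Note that
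$$8\operatorname{Im}(\alpha\pm\beta)=\mu(r_+\pm r_-)\operatorname{Im}\sigma.\tag{4}$$

We always assume $\operatorname{Im}\sigma\ge0$. Until §5, replace $\Lambda$ by a number $\lambda$. Call $(\sigma,m,\lambda)$ *admissible* if $\lambda=\langle\Lambda Y,Y\rangle$ for some $Y\in C^\infty(S^3)$ with $\|Y\|_{L^2}=1$ and $\partial_{\varphi_j}Y=im_jY$.

Put $y=\log z$ and $s=z/(1+z)$, and let a dot denote $\partial_y$. With $v=(1+z)^{1/2}u$ and $F=\frac14z(1+z)^{-1/2}f$, the equation $Pu=f$ becomes
$$\ddot v+Qv=F,\qquad Q=sW-\frac s2+\frac{s^2}4=\alpha^2(1-s)-\beta^2s(1-s)+\frac{\sigma^2s^2}{1-s}-\Big(\lambda+\frac12\Big)s+\frac{s^2}4.\tag{5}$$
For real parameters, **every term of $Q$ is convex in $s$**. So $Q$ first decreases and then increases as a function of $y$ (either part may be empty).

Near infinity, put $\rho=2\sqrt z$ and $v=\rho^{-1/2}e^{i\sigma\rho}\psi$. Then
$$\psi''+2i\sigma\psi'=H:=\rho^{-2}V\psi+4e^{-i\sigma\rho}\rho^{-3/2}F,\qquad V=4\sigma^2z-4Q-\tfrac14.\tag{6}$$
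The function $V$ is a polynomial in $s$ and tends to $4\lambda+4\sigma^2+\frac34$ at infinity. For $\sigma\neq0$, outgoing solutions satisfy
$$\psi(\rho)=\psi(\infty)+\int_\rho^\infty\frac{e^{2i\sigma(\rho'-\rho)}-1}{2i\sigma}H\,d\rho',\qquad \psi'(\rho)=-\int_\rho^\infty e^{2i\sigma(\rho'-\rho)}H\,d\rho'.\tag{7}$$

For $F=0$ there are two distinguished solutions. The first is the Frobenius solution $v_H=z^{-i\alpha}(1+O(z))$, which corresponds to smoothness at $r_+$ in regular coordinates. The second, $v_\infty$, is obtained by iterating (7) with $\psi(\infty)=1$. Integrating along rays shows that $\psi\to1$ also as $\rho\to\infty$ in the complex sector $\operatorname{Im}(\sigma\rho)\ge0$ [O, Ch. 7].

Both solutions are entire in $\lambda$, continuous for $\sigma\ne0$, and holomorphic for $\operatorname{Im}\sigma>0$. The solution $v_H$ is also continuous at $\sigma=0$.

Our sources $F$ are smooth, vanish for large $y$, and are $O(e^y)$. If $\mathcal W=v_H\dot v_\infty-\dot v_Hv_\infty\ne0$, we solve (5) by
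$$v(y)=\mathcal W^{-1}\int v_H(\min(y,y'))\,v_\infty(\max(y,y'))\,F(y')\,dy'.\tag{8}$$
This solution is bounded, satisfies (7), and has $\dot v+i\alpha v\to0$ as $y\to-\infty$. If $\operatorname{Im}\sigma>0$, it decays exponentially at both ends.

## 3. Mode stability

**Lemma 2.** *Let $\sigma\ne0$. If $\sigma$ and $\lambda$ are real, or if $(\sigma,m,\lambda)$ is admissible, then $\mathcal W\ne0$.*

*Proof.* Suppose that $v_H$ is a multiple of $v_\infty$. Put $\nu=\alpha+\beta$ and
$$w=z^{-i\alpha}(1+z)^{-i\beta-1/2}v_H=z^{-2i\alpha}(1+O(z)).$$
By (3),
$$\big[z(1+z)w'+2i(\alpha+\nu z)w\big]'+(\sigma^2z-i\nu-\nu^2-\lambda)w=0.$$
The bracket vanishes at $z=0$.

Continue $w$ to the ray $z\in(i/\sigma)\mathbb R_+$, which lies in $\operatorname{Re}z\ge0$. On this ray $\arg(\sigma\rho)\in[\pi/4,3\pi/4]$, so $w$ decays faster than any power. Hence the integral along the ray
$$\tilde w(\xi)=\int e^{i\sigma\xi z}w(z)\,dz$$
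is smooth on $[0,\infty)$. By Watson's lemma, as $\xi\to\infty$ we have $\tilde w\sim c_0\xi^{2i\alpha-1}$ with $c_0\ne0$, and $\tilde w'=O(\xi^{-2})$.

Integration by parts produces no boundary terms and gives
$$(\xi^2\tilde w')'+2ih\tilde w'+(ih'+2\alpha\sigma\xi-\nu^2-\lambda)\tilde w=0,\qquad h=\tfrac\sigma2(\xi^2-1)-\nu\xi.$$
Therefore $U=e^{i\sigma(\xi+1/\xi)/2}\xi^{-i\nu}\tilde w$ solves
$$(\xi^2U')'+\Big[\frac{\sigma^2}4(\xi-\xi^{-1})^2+\sigma(\alpha-\beta)\xi+\sigma(\alpha+\beta)\xi^{-1}-\lambda\Big]U=0.\tag{9}$$

If $\sigma$ and $\lambda$ are real, then $\operatorname{Im}(\xi^2U'\bar U)=h|\tilde w|^2+\xi^2\operatorname{Im}(\tilde w'\overline{\tilde w})$ is constant. Its limits at $0$ and $\infty$ are $-\frac\sigma2|\tilde w(0)|^2$ and $\frac\sigma2|c_0|^2$, a contradiction.

If $\operatorname{Im}\sigma>0$, then $U$ decays exponentially at both ends. Multiply (9) by $\bar U/\sigma$, integrate, and take the imaginary part. Admissibility gives $\lambda=\lambda'-\sigma^2\lambda''$ with $\lambda',\lambda''\ge0$. Together with (4), this makes every term nonnegative. Hence $U=0$, a contradiction. ∎

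**Lemma 3.** *Fix $m$ and $\lambda_0=\ell(\ell+2)/4$, where $\ell\in\mathbb N_0$.*

*(i) At $(\sigma,\lambda)=(0,\lambda_0)$, we have $(1+z)^{-1/2}v_H\sim c_0z^{\ell/2}$ as $z\to\infty$, with $c_0\ne0$.*

*(ii) For $(\sigma,\lambda)$ near $(0,\lambda_0)$ with $\sigma\ne0$, we have $\mathcal W\ne0$, and $v_\infty/\mathcal W$ is uniformly bounded on compact sets of $y$.*

*Proof.* (i) Infinity is a regular singular point of (3), with solutions asymptotic to $z^{\ell/2}$ and $z^{-1-\ell/2}$. If $c_0=0$, then $v_H,\dot v_H\to0$ there. The constant $\operatorname{Im}(\dot v_H\bar v_H)=-\alpha$ is then zero, so $Q<0$. But then $v_H$ increases from the value $1$, a contradiction.

(ii) Let $V_0=4\lambda_0+\frac34$. For parameters near $(0,\lambda_0)$ and $\rho\ge R$, with $R$ large and fixed, we have $|V-V_0|\le\frac12$. For the function $\psi$ belonging to $v_\infty$, (6) gives
$$\Big(\rho|\psi'|^2-\frac{V_0}\rho|\psi|^2\Big)'=(1+4\rho\operatorname{Im}\sigma)|\psi'|^2+\frac{V_0}{\rho^2}|\psi|^2+\frac2\rho\operatorname{Re}\big((V-V_0)\psi\bar\psi'\big)\ge\frac{|\psi|^2}{2\rho^2}.$$
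Thus $\int_R^\infty|\psi|^2\rho^{-2}d\rho\le2V_0|\psi(R)|^2/R$.

Normalize $v_\infty$ to have unit Cauchy data at $y=0$. If (ii) fails, its Wronskian with $v_H$ tends to zero along some sequence $(\sigma,\lambda)\to(0,\lambda_0)$. A subsequence of these solutions converges locally to a nonzero multiple of $v_H$. Fatou's lemma then gives $\int_0^\infty|v_H|^2dy<\infty$, contradicting (i). ∎

## 4. A polynomial bound at real frequencies

**Proposition 4.** *There are $C,N$ with the following property. Let $(\sigma,m,\lambda)$ be admissible with $\sigma\in\mathbb R\setminus\{0\}$, and put $M=2+|\sigma|+|m|+|\lambda|^{1/2}$. Then the solution (8) satisfies*
$$\sup|v|\le CM^N\|F\|,\qquad \|F\|:=\int(1+|y|)|F|\,dy.$$

*Proof.* Write $X_1\preceq X_2$ for $X_1\le CM^NX_2$, with $C,N$ depending only on the metric. Let
$$X=\sup|v|,\qquad j=\operatorname{Im}(\dot v\bar v),\qquad \mathcal E=|\dot v|^2+Q|v|^2,\qquad K=\inf|j|+X\|F\|+\|F\|^2.$$
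Since $\partial_yj=\operatorname{Im}(F\bar v)$, we have $|j|\le K$ everywhere. From (5) and $\lambda\ge-C\sigma^2$,
$$|Q-\alpha^2|\le CM^2z,\qquad |V|\le CM^2,\qquad Q\le C\sigma^2z+CM^2z^{-1}-\tfrac14\quad\text{for }z\ge1.\tag{10}$$
Steps 1 and 2 show that $X^2\preceq K$. Step 3 removes the flux term $\inf|j|$.

*Step 1: the ends.* For a large constant $C_0$, define $y_-$ by $z=(C_0M^2)^{-1}$, and $y_+$ by $\rho=\rho_+:=C_0M^2/|\sigma|$. Then $|Q|\preceq1$ on $y\le y_+$, and $Q>0$ on $y\ge y_+$.

By (10), $|\partial_y(e^{i\alpha y}v)|\le CM^2e^yX+\int_{-\infty}^y|F|$. The integral of this over $y\le y_-$ is at most $X/2+\|F\|$. Hence $|v|$ has a limit at $-\infty$, and
$$X\le2\sup_{y\ge y_-}|v|+2\|F\|,\qquad j(-\infty)=-\alpha|v|^2(-\infty),\qquad \mathcal E(-\infty)=-2\alpha j(-\infty)\preceq K.\tag{11}$$

On $\rho\ge\rho_+$, the $V$-term in (7) can be absorbed, so
$$|\psi|+|\psi'/\sigma|\le C\big(|\psi(\infty)|+\rho_+^{1/2}\|F\|\big).$$
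Since $j(+\infty)=\frac\sigma2|\psi(\infty)|^2$, we have $|\psi(\infty)|^2\le\rho_+K$. Therefore
$$\sup_{y\ge y_+}|v|^2\preceq K,\qquad \mathcal E(y_+)\preceq K.\tag{12}$$

*Step 2: convexity.* On $y\le y_+$, interpolation on unit intervals using (5) gives $|\dot v|\preceq X+\|F\|$. Also
$$\dot{\mathcal E}=\dot Q|v|^2+2\operatorname{Re}(F\dot{\bar v}).$$
Integrate this from $-\infty$ where $Q$ decreases, and from $y_+$ where $Q$ increases. In both cases the first term has a favourable sign, so $\mathcal E\preceq K$ on $y\le y_+$.

The set $I=\{Q<0\}$ is an interval, possibly empty. We have shown that $|\dot v|^2\preceq K$ on $(-\infty,y_+]\setminus I$. If $I$ extends to $-\infty$, then $\alpha=0$ and $\dot v\to0$ there. Pairing (5) with $\bar v$ on $I$ thus gives
$$\int_I|\dot v|^2+|Q||v|^2\preceq K':=K+X\sqrt K.$$
Consequently
$$|v(y)-v(y')|\preceq(1+|y-y'|)\sqrt{K'}\qquad(y,y'\le y_+).\tag{13}$$

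By (10), for a large constant $C_1$ we have $Q\le-\frac18$ on
$$I_0=\{y:\ C_1M^2\le z\le(C_1\sigma^2)^{-1}\}.$$
So every unit subinterval of $I_0$ contains a point where $|v|^2\preceq K'$. The set $[y_-,y_+]\setminus I_0$ has length $O(\log M)$. Hence every point of $[y_-,y_+]$ is within $O(\log M)$ of such a point or of $y_+$.

Now (11)–(13) give $X^2\preceq K+X\sqrt K$. Absorbing the terms linear in $X$, we obtain
$$X^2\preceq\inf|j|+\|F\|^2.\tag{14}$$

*Step 3: the flux.* If $\alpha\sigma\ge0$, then $j(-\infty)j(+\infty)\le0$. So $\inf|j|=0$, and we are done. Assume from now on that $\alpha\sigma<0$ (superradiance).

Suppose there is a *barrier*: $Q\le-\kappa^2$ on $|y-y_*|\le d$, where $\kappa\le M$ and $\kappa d\ge1$. On this interval, pair (5) with $\chi^2\bar v$, where $\chi=\sinh\frac\kappa2(d-|y-y_*|)$. Since $\dot\chi^2=\frac{\kappa^2}4(1+\chi^2)$,
$$\int|\partial_y(\chi v)|^2+\tfrac34\kappa^2|\chi v|^2\le\tfrac12\kappa^2d\,X^2+e^{\kappa d}X\|F\|.$$
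The left side is at least $\kappa\int\chi^2|j|\ge(\sinh\kappa d-\kappa d)\inf|j|$. Thus
$$\inf|j|\le C\big(Me^{-\kappa d/2}X^2+X\|F\|\big).$$
By (14), the proposition follows if $\kappa d\ge C_2\log M$ for a suitable constant $C_2$.

*Large $M$.* Since $A(r_+)=8r_+\alpha$ and $A\sim\sigma r^4$, the function $A$ vanishes at some $r_*>r_+$. Put $n_1=m_1-a\sigma\sin^2\theta$ and $n_2=m_2-b\sigma\cos^2\theta$. For every $\theta$,
$$A=\sigma r^2\Sigma-a(r^2+b^2)n_1-b(r^2+a^2)n_2.$$
Hence $|\sigma|r_*^2\le C(|n_1|+|n_2|)$. By (1),
$$\mathscr C_Y:=\langle\mathscr CY,Y\rangle\ge\int(n_1^2+n_2^2)|Y|^2.$$
It follows that $|\sigma|r_*^2+|m|\le C\mathscr C_Y^{1/2}$. Also $m\ne0$ and $\mathscr C_Y-4\lambda=O(\sigma^2+|m|^2)$, so $\mathscr C_Y\asymp M^2$.

Let $z_*=z(r_*)$, and consider the interval $\varepsilon\le(z-z_*)/(1+z_*)\le2\varepsilon$. There $|A|\le CM(z-z_*)$ and $r^4\Delta_r\ge z(1+z)^2$, so $A^2/(r^4\Delta_r)\le C\varepsilon M^2$. For a small fixed $\varepsilon$, the first expression in (3) gives $W\le-M^2/C$.

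On this interval $s$ is bounded below, and so is its length in $y$. It is therefore a barrier with $\kappa d\ge M/C$. This settles all $M\ge M_0$, for some $M_0$.

*Bounded $M$.* If $M\le M_0$ and $|\sigma|\le\sigma_0$ is small enough, then $I_0$ is a sufficiently long barrier. The remaining parameters lie in a compact set on which $\sigma\ne0$. There $|\mathcal W|$ is bounded below by Lemma 2, $|v_H|\le C$, and $|v_\infty|\le C(1+\max(-y,0))$. The estimate follows directly from (8). ∎

## 5. An estimate for forward solutions

Let $H^n=H^n(\mathbb R_t\times S^3)$, and define
$$\|u\|_{\gamma,n}=\sum_{k\le n}\ \sup_{r\ge r_X}r^\gamma\|(r\partial_r)^ku(r)\|_{H^n}.$$

**Proposition 5.** *For every $\epsilon>0$ and $n$ there are $C,n'$ such that the forward solution of $P\phi=f\in C_c^\infty(\{t>0\})$ satisfies*
$$\|\phi\|_{1,n}+\|T\phi\|_{3/2,n}\le C\|f\|_{1+\epsilon,n'}.$$

*Proof. Step 1: truncation.* Let $\Pi_L$ project onto the spherical harmonics of degree at most $L$. We first solve $\Pi_LP\phi_L=\Pi_Lf$ in $r>r_+$, with $\phi_L=\Pi_L\phi_L$.

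Take the Fourier transform $\int e^{i\sigma\bar t}(\cdot)\,d\bar t$ and fix $m$. The equation becomes (5), with $\lambda$ replaced by the matrix $\Lambda_L=\Pi_L\Lambda\Pi_L$. Since $\bar t\ge0$ on the support of $f$, the source is holomorphic in $\sigma$ and satisfies $|F|\le Ce^y$ on $\operatorname{Im}\sigma\ge0$.

Substitute $\Lambda_L$ into the entire functions $v_H,v_\infty,\mathcal W$ of $\lambda$. Its eigenvalues are admissible, so the matrix $\mathcal W$ is invertible for $\sigma\ne0$ by Lemma 2. Thus (8) defines a solution $v(\sigma,y)$, holomorphic for $\operatorname{Im}\sigma>0$ and continuous up to $\mathbb R\setminus\{0\}$. Define $\phi_L$ by inverting the Fourier transform on the real axis.

*Step 2: causality.* Fix $L$ and $y$. As $\sigma\to0$, the eigenvalues of $\Lambda_L$ tend to numbers $\ell(\ell+2)/4$. Lemma 3(ii) and Cauchy's formula on small circles about these numbers show that $v(\sigma,y)$ stays bounded.

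For large $\sigma$, write $Q=\sigma^2q_2+\sigma q_1+q_0$ with Hermitian matrices $q_j(y)$. Here $q_0$ is bounded, and
$$q_2=\tfrac{\mu^2}{64}(1-s)(r_+^2-sr_-^2)+zs+\tfrac s4\Pi_Lq\Pi_L$$
is uniformly positive. For $\operatorname{Im}\sigma>0$, pair (5) with $\sigma v/|\sigma|$ and take the imaginary part:
$$\operatorname{Im}\sigma\int\Big(|\sigma|^{-1}\big(|\dot v|^2-\langle q_0v,v\rangle\big)+|\sigma|\langle q_2v,v\rangle\Big)dy\le\|F\|_{L^1}\sup|v|.$$
For large $|\sigma|$ the integral controls $\sup|v|^2$. Altogether,
$$|v(\sigma,y)|\le C(1+1/\operatorname{Im}\sigma).$$

By the Paley–Wiener theorem [RS, Thm IX.16], the boundary value of a holomorphic function with this bound is the Fourier transform of a distribution supported in $[0,\infty)$. Since $v$ is locally bounded up to the real axis, this boundary value is $v|_{\mathbb R}$. Hence $\phi_L=0$ for $\bar t<0$.

*Step 3: the exterior estimate.* For real $\sigma$ the matrix $\Lambda_L$ is Hermitian, so $M$ defines an operator. For even $n$ we have $\|M^nu\|_{L^2}\asymp\|u\|_{H^n}$ on the range of $\Pi_L$, uniformly in $L$. This follows by induction from $-\Delta_{S^3}=4\Lambda_L-\Pi_LqT^2$.

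Proposition 4, Plancherel's theorem and Minkowski's inequality now give, uniformly in $L$,
$$\sup_y\|v(y)\|_{H^n}\le C\int(1+|y|)\|F(y)\|_{H^{n'}}dy\le C\|f\|_{1+\epsilon,n'}.$$
This is the case $k=0$ of the following bound, valid on $\rho\ge\rho_1$ for any $\rho_1>0$:
$$\|\partial_\rho^k\psi\|_{H^n}\le C\rho^{1/2-k}\|f\|_{1+\epsilon,n'}.$$
The general case follows by induction on $k$, increasing $n'$. Indeed, differentiating (6) $k$ times and integrating from infinity gives
$$\|\partial_\rho^{k+1}\psi\|_{H^n}\le\int_\rho^\infty\|\partial_\rho^kH\|_{H^n}\,d\rho',$$
and the integrand is $O(\rho'^{-3/2-k})$.

Now $\psi$ is the Fourier transform of $\rho^{1/2}(1+z)^{1/2}\phi_L$ with respect to $\bar t-\rho$. Away from $r_+$, the difference $\bar t-\rho-t$ and the angular shifts are symbols of order zero. So for each $r_1>r_+$,
$$\sup_{r\ge r_1}r\|(r\partial_r)^k\phi_L\|_{H^n}\le C\|f\|_{1+\epsilon,n'}.\tag{15}$$

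By Arzelà–Ascoli, a subsequence of $\phi_L$ converges locally smoothly in $r>r_+$. The limit solves $P\phi=f$ and vanishes for $\bar t<0$, so it is the forward solution. Hence (15) holds for $\phi$.

*Step 4: the red-shift.* Let $k\ge0$ and $P^{(k)}=P+k\Delta_r'\partial_r$. We claim that for some $r_1>r_+$, every smooth real $u$ vanishing for $t\le0$ satisfies
$$\int_{r\le r_1}|\partial u|^2\le C\int_{r\le r_1}|P^{(k)}u|^2+C\int_{r=r_1}|\partial u|^2.\tag{16}$$

Let $\mathbb T$ be the energy-momentum tensor of $u$, and let $Z=-\nabla t$. Up to a term involving $P^{(k)}u$, the divergence of $\mathbb T(e^{\kappa r}Z,\cdot)$ is $e^{\kappa r}$ times the quadratic form
$$\kappa\,\mathbb T(Z,\nabla r)+\big[\mathbb T^{\mu\nu}\nabla_\mu Z_\nu-k\Sigma^{-1}\Delta_r'\,\partial_ru\,Zu\big].$$
The vector $\nabla r$ is future timelike for $r<r_+$ and future null at $r_+$. So on $r\le r_+$ the first term is positive for $du\ne0$, except when $r=r_+$ and $du$ is a multiple of $dr$.

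For $r=r_+$ and $du=dr$, the bracket equals
$$(\nabla r)(Zr)-(k+\tfrac12)\Sigma^{-1}\Delta_r'\,Zr.$$
This is positive: $Zr<0$, and $(\nabla r)(Zr)=0$ because $\nabla r$ is a combination of $T,\partial_{\varphi_1},\partial_{\varphi_2}$ there.

By compactness, for large $\kappa$ the form is positive definite on $r\le r_+$, and hence on some $r\le r_1$. Integrate over $\{r\le r_1,\ t\le\tau\}$. The fluxes through $t=\tau$ and $r=r_X$ have a favourable sign, and $\tau\to\infty$ gives (16).

By (3), $P$ commutes with $T$ and with $4\Lambda=-\Delta_{S^3}+qT^2$. These operators control the $H^n$ norms. Moreover $P^{(k)}\partial_r^k\phi-\partial_r^kf$ consists of $(t,\omega)$-derivatives of $\partial_r^i\phi$ with $i\le k$, and it vanishes for $k=0$.

Apply (16) to $T^i\Lambda^l\partial_r^k\phi$ for $k=0,1,\dots$ in turn, using (15) for the boundary terms and integrating from $r_1$ to recover $\phi$ itself. This bounds all derivatives of $\phi$ in $L^2(\{r\le r_++1\})$. Sobolev embedding in $r$ completes the estimate for $\|\phi\|_{1,n}$.

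Finally, (2) gives, for any function $u$,
$$2\partial_r(r^{3/2}Tu)=r^{-1/2}(\mathcal Du-Pu).\tag{17}$$
For $u=\phi$ the right side is $O(r^{-3/2})$ in $H^n$, as are its $r\partial_r$-derivatives. Integrating from $r_X$ bounds $\|T\phi\|_{3/2,n}$. ∎

## 6. The tail

Fix $0<\epsilon<\frac12$, and a smooth cutoff $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

**Lemma 6.** *Let $p\ge0$. If $\Psi$ is smooth, vanishes for $t\le t_0$, and $P\Psi\in\mathcal O(t^pr^{-1-\epsilon})$, then $\Psi\in\mathcal O(t^pr^{-1})$.*

*Proof.* Say that $u\in\mathcal N^\gamma$ if each norm $\|u\|_{\gamma,n}$, restricted to $t\le\tau$, is $O(\tau^{p+1/2})$. Let $u$ be smooth and vanish for $t\le t_0$. Apply Proposition 5 to the source $\chi(t-\tau)\chi(r/R)Pu$ and let $R\to\infty$. This gives
$$Pu\in\mathcal N^{1+\epsilon}\ \Longrightarrow\ u\in\mathcal N^1\ \text{ and }\ Tu\in\mathcal N^{3/2}.$$

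The scaling field $S=tT+r\partial_r$ commutes with $P_\flat$. So by (2),
$$PS^k\Psi=S^kP\Psi+\sum_{i<k}(r^{-2}\mathcal D+\mathcal DT)S^i\Psi.$$
By induction, $S^k\Psi\in\mathcal N^1$ and $TS^k\Psi\in\mathcal N^{3/2}$ for all $k$. Hence $(tT)^k\Psi=(S-r\partial_r)^k\Psi\in\mathcal N^1$. Sobolev embedding on $[\tau,2\tau]\times S^3$, with $t$ rescaled, finishes the proof. ∎

Let $\mathcal A^\gamma$ be the Fréchet space of $t$-independent functions in $\mathcal O(r^{-\gamma})$.

**Lemma 7.** *For non-integer $\gamma\in(0,2)$, $P_0$ is an isomorphism of $\mathcal A^\gamma$. If $f\in\mathcal A^\gamma$ with $2<\gamma<3$, then*
$$P_0^{-1}f\in-\frac1{4\pi^2r^2}\int_{r>r_+}f\,r\,dr\,d\omega+\mathcal A^\gamma.$$

*Proof.* Injectivity is Lemma 3(i), applied to each spherical harmonic. For existence, let $\gamma\in(0,3)$ be a non-integer. We use two facts.

(a) *$L_\flat$ maps $\mathcal A^\gamma$ onto itself.* On harmonics of degree $\ell$, $L_\flat=(r\partial_r-\ell)(r\partial_r+\ell+2)$. Integration from $\infty$ or from $r_X$ gives each factor a right inverse on $r^{-\gamma}L^\infty$, of norm at most $1/\operatorname{dist}(\gamma,\mathbb Z)$. The components of the source decay rapidly in $\ell$, so we may sum. The equation controls the radial derivatives.

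(b) *If $f\in\mathcal A^2$, then $P_0u=f$ has a solution in $\mathcal A^1$.* By Lemma 6, the forward solution of $P\Psi=(1-\chi(t/t_0))f$ lies in $\mathcal O(r^{-1})$. Its time derivatives therefore tend to zero. Any subsequential limit of $\Psi(t,\cdot)$ as $t\to\infty$ is a solution.

Now let $f\in\mathcal A^\gamma$. By (a), choose $u'\in\mathcal A^\gamma$ with $L_\flat u'=f$. By (b), choose $u''\in\mathcal A^1$ with $P_0u''=f-P_0u'\in\mathcal A^{\gamma+2}$.

By (2), $L_\flat u''\in\mathcal A^\gamma$. So by (a), $u''$ differs from an element of $\mathcal A^\gamma$ by a decaying harmonic function outside a ball in $\mathbb R^4$. Such a function lies in $\mathbb Cr^{-2}+\mathcal A^3$. Thus $u=u'+u''\in\mathbb Cr^{-2}+\mathcal A^\gamma$ solves $P_0u=f$.

For $\gamma<2$, the inverse is continuous by the open mapping theorem. For $\gamma>2$, the coefficient of $r^{-2}$ is found by integrating $\partial_r\big(r\Delta_r\partial_r\int u\,d\omega\big)=r\int f\,d\omega$ over $r>r_+$. ∎

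**Proof of Theorem 1.** Take $t_0$ so small that $\phi$ has compact support in $0\le t\le2t_0$. Since $t_0$ can be arbitrarily small, it suffices to prove the bounds on $t\ge2t_0$. Write $T^{-1}=\int_0^t$ and $\Phi=T^{-2}\phi$. Since $T^2P\Phi=0$,
$$P\Phi=tf_0+f_1,\qquad f_0=P_1\phi_0+P_2\phi_1,\qquad f_1=P_2\phi_0.$$

*Step 1: an approximate solution.* Put $\Theta=r^{-2}\sqrt{t(t+2r)}$. Direct computation gives
$$P_\flat\Theta=0,\qquad T^2\Theta=-E,\qquad P_\flat(tr^{-2}+r^{-1})=0,$$
$$\Theta_1:=\Theta-tr^{-2}-r^{-1}=-\big(t+r+\sqrt{t(t+2r)}\big)^{-1}\in\mathcal O(t^{-1}).$$

By Lemma 7, $u_0=P_0^{-1}f_0=-cr^{-2}+w_0$ with $w_0\in\mathcal A^{3-\epsilon}$. By (2),
$$P_1u_0\in-cr^{-1}+\mathcal A^{2-\epsilon},\qquad P_0r^{-1}\in-r^{-1}+\mathcal A^3.$$
So $P_0u_1=f_1-P_1u_0$ has a solution $u_1=-cr^{-1}+w_1$ with $w_1\in\mathcal A^{2-\epsilon}$. Then $P(tu_0+u_1)=tf_0+f_1$. Define
$$\Phi_{\rm app}=-c\,\Theta+\chi(r/t)(tw_0+w_1).$$

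We estimate $P(\Phi-\Phi_{\rm app})$ using (2).

- On $r\le t$, it equals $cP\Theta_1=c(P-P_\flat)\Theta_1\in\mathcal O(t^{-1}r^{-2}+t^{-2})$.
- On $r\ge t$, we have $P\Theta=(P-P_\flat)\Theta\in\mathcal O(t^{-1/2}r^{-3/2})$, and $P\Phi$ has compact support. The $\chi$-term contributes only on $t\le r\le2t$, where its contribution is $\mathcal O(t^{-2+\epsilon})$.

All these terms lie in $\mathcal O(t^{-1+2\epsilon}r^{-1-\epsilon})$.

Let $\chi_0=1-\chi(t/t_0)$. The commutator $[P,\chi_0](\Phi-\Phi_{\rm app})$ is supported in $t_0\le t\le2t_0$. It is $\mathcal O(r^{-3/2})$, because $(r\partial_r+\frac32)\Theta\in\mathcal O(r^{-5/2})$ there. Hence
$$\Psi=T^{-1}\big(\chi_0(\Phi-\Phi_{\rm app})\big)\quad\text{satisfies}\quad P\Psi\in\mathcal O(t^{2\epsilon}r^{-1-\epsilon}).$$
Lemma 6 gives $\Psi\in\mathcal O(t^{2\epsilon}r^{-1})$.

*Step 2: the region $r\ge t$.* By (17), $\partial_r(r^{3/2}T\Psi)\in\mathcal O(t^{2\epsilon}r^{-3/2})$. Integrate outward from $r=t+r_X$. This shows that $r^{3/2}T\Psi\in\mathcal O(t^{-1/2+2\epsilon})$ on $r\ge t$, and that it converges with all derivatives as $r\to\infty$.

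For $t\ge2t_0$,
$$e:=\phi-cE=T^3\Psi+T^2\big[\chi(r/t)(tw_0+w_1)\big].$$
The last term is supported in $t\le r\le2t$ and is $\mathcal O(t^{-4+\epsilon})$. Therefore
$$e\in\mathcal O\big(t^{-3+2\epsilon}r^{-1}(1+r/t)^{-1/2}\big).\tag{18}$$
This proves the theorem on $r\ge t$, including the statement about the radiation field.

*Step 3: the region $r\le t$.* We have
$$P_0e=-cPE-P_1Te-P_2T^2e.$$
Now $P_\flat E=0$, and $P_0-L_\flat=r^{-2}\mathcal D$ annihilates $t^{-3}$. Also $E-t^{-3}\in\mathcal O(rt^{-4})$ on $r\le t$. So (2) gives $PE\in\mathcal O(t^{-1}E)$ everywhere. Since $P_1=r\mathcal D$ and $P_2\in\mathcal O(1)$, (18) gives
$$P_0e\in\mathcal O\big(t^{-4+2\epsilon}(1+r/t)^{-1/2}\big)\subset\mathcal O(t^{-4+3\epsilon}r^{-\epsilon}).$$

For each $t$ and $k$, $(tT)^ke(t,\cdot)$ lies in $\mathcal A^\epsilon$, and $tT$ commutes with $P_0$. Lemma 7 therefore gives $e\in\mathcal O(t^{-4+3\epsilon})$. Since $\epsilon$ is arbitrary, the theorem follows. ∎

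## Appendix. Normally hyperbolic trapping

We recover Theorem 1.2 of [P]. Let $\zeta$ be dual to $z$ and let $\eta$ be the angular covector. By (3), the rescaled dual metric function is
$$G=4\big(z(1+z)\zeta^2-W\big),\qquad\text{with }\ 4\lambda=|\eta|^2_{S^3}-\sigma^2q.$$
The functions $\sigma,m_1,m_2,\lambda$ Poisson-commute with each other and with $z,\zeta$. The trapped set is $\Gamma=\{\zeta=W=\partial_zW=0,\ z>0\}$, minus the zero section. On $\Gamma$,
$$(1+z)\,\partial_z^2W=\partial_z^2\big((1+z)W\big)=2\sigma^2+2\alpha^2z^{-3}>0.$$
Indeed, $\sigma=\alpha=W=0$ would force $\eta=0$.

Near $\Gamma$ we can therefore write $W=W_0+z(1+z)k^2$. Here $W_0$ depends only on $(\sigma,m,\lambda)$, and $k(z,\sigma,m,\lambda)$ is smooth, with $k=0$ and $\partial_zk>0$ on $\Gamma$. Put $\varphi_\pm=\zeta\pm k$. Then $G=4z(1+z)\varphi_+\varphi_--4W_0$, so
$$H_G\varphi_\pm=\pm\nu_\pm\varphi_\pm,\qquad \nu_\pm=\pm\{4z(1+z)\varphi_\mp,\varphi_\pm\}.$$

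On $\Gamma$ we have $\{\varphi_-,\varphi_+\}=2\partial_zk>0$ and $\nu_\pm=8z(1+z)\partial_zk>0$. Since also $dG\ne0$ and $H_G\varphi_\pm=0$ there, the differentials $dG,d\varphi_+,d\varphi_-$ are independent. Thus $\Gamma^\pm=\{\varphi_\pm=0\}$ are smooth invariant hypersurfaces of the light cone, meeting transversally in $\Gamma$. ∎

## References

- [AAG] Y. Angelopoulos, S. Aretakis, D. Gajic, *Late-time asymptotics for the wave equation on spherically symmetric, stationary spacetimes*, Adv. Math. 323 (2018).
- [CL] M. Cvetič, F. Larsen, *General rotating black holes in string theory: greybody factors and event horizons*, arXiv:hep-th/9705192.
- [CPWZ] M. Cvetič, C. N. Pope, B. F. Whiting, H. Zhang, *Mode stability for massless scalars in five-dimensional black hole backgrounds*, arXiv:2207.01653.
- [DR1] M. Dafermos, I. Rodnianski, *Lectures on black holes and linear waves*, arXiv:0811.0354.
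- [DR2] M. Dafermos, I. Rodnianski, *A new physical-space approach to decay for the wave equation with applications to black hole spacetimes*, arXiv:0910.4957.
- [DRSR] M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman, *Decay for solutions of the wave equation on Kerr exterior spacetimes III*, arXiv:1402.7034.
- [FS] V. Frolov, D. Stojković, *Particle and light motion in a space-time of a five-dimensional rotating black hole*, Phys. Rev. D 68 (2003), 064011.
- [G] D. Gajic, *Late-time asymptotics for geometric wave equations with inverse-square potentials*, arXiv:2203.15838.
- [H1] P. Hintz, *A sharp version of Price's law for wave decay on asymptotically flat spacetimes*, arXiv:2004.01664.
- [H2] P. Hintz, *Linear waves on asymptotically flat spacetimes. I*, arXiv:2302.14647.
- [LMTT] P. Laul, J. Metcalfe, S. Tikare, M. Tohaneanu, *Localized energy estimates on Myers–Perry space-times*, arXiv:1401.0465.
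- [M] G. Moschidis, *The $r^p$-weighted energy method of Dafermos and Rodnianski in general asymptotically flat spacetimes and applications*, arXiv:1509.08489.
- [MTT] J. Metcalfe, D. Tataru, M. Tohaneanu, *Price's law on nonstationary space-times*, Adv. Math. 230 (2012).
- [O] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.
- [P] P.-B. Peters, *Price's law for scalar waves on 1+4 dimensional subextremal Myers–Perry spacetimes*, arXiv:2610.33812.
- [PV] O. Petersen, A. Vasy, *Dual modes in Kerr spacetimes and the Whiting transform: mode stability revisited*, arXiv:2608.26034.
- [RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics II*, Academic Press, 1975.
- [SR] Y. Shlapentokh-Rothman, *Quantitative mode stability for the wave equation on the Kerr spacetime*, arXiv:1302.6902.
- [SW] *On mode stability via Seiberg–Witten theory*, arXiv:2612.02455.
- [W] B. F. Whiting, *Mode stability of the Kerr black hole*, J. Math. Phys. 30 (1989).
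- [Wu] S.-Q. Wu, *Separability of the massive Dirac equation in 5-dimensional Myers–Perry black hole geometry and its relation to a rank-three Killing–Yano tensor*, Phys. Rev. D 78 (2008), 064052.
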